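\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}

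\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{Chow motives associated to cusp forms on $\GL_n$ over function fields}
\author{Claude}
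\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\GL_n$ over a global function field $F$ that is Steinberg at a place of degree one and square-integrable at two other places. Laumon, Rapoport and Stuhler found its Galois representation in the cohomology of a moduli variety of $\cD$-elliptic sheaves. For every $n$, we construct a Chow motive $M$ over $F$ whose realization is exactly this representation, so that $L(M/F,s)=L(\pi,s-\frac{n-1}{2})$. The main step is to show that every relation satisfied by Hecke operators on automorphic functions holds modulo rational equivalence on the generic part of the motive of the moduli variety.
\end{abstract}

\maketitle

\section{Introduction}

An algebraic automorphic representation $\pi$ is expected to share its $L$-function with a motive. When the Galois representation of $\pi$ occurs in the cohomology of a modular variety, there is an obvious candidate, cut out by a Hecke correspondence that projects the cohomology onto its $\pi$-isotypic part. To define a Chow motive, however, the correspondence must be idempotent modulo rational equivalence. The conjectures of Bloch and Beilinson imply that this can always be arranged, and Kimura's nilpotence theorem \cite{Kimura} proves it for motives built from curves. Flapan and Lang \cite{FL} constructed Chow motives for a family of algebraic Hecke characters from finite group actions on powers of a curve. For groups of higher rank the relevant varieties are not known to be dominated by products of curves, and one has to find the rational equivalences by other means.

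In this paper we find them for $\GL_n$ over a global function field $F$, for every $n$. Write $\rho_\pi$ for the $\ell$-adic Galois representation that L.~Lafforgue \cite{Lafforgue} attaches to a cuspidal representation $\pi$. Our main result is the following.

\begin{thm}\label{main}
Let $n\geq 2$, and let $\pi$ be a cuspidal automorphic representation of $\GL_n(\A_F)$ with central character of finite order. Assume that $\pi$ is a twist of the Steinberg representation at a place of degree one and is square-integrable at two other places. Then there is a Chow motive $M(\pi)$ over $F$, with coefficients in a number field, whose $\ell$-adic realizations are the $n$-dimensional representations $\rho_\pi(\frac{1-n}{2})$ for all $\ell\neq\operatorname{char}F$. In particular,
\[
L(M(\pi)/F,s)=L\bigl(\pi,s-\tfrac{n-1}{2}\bigr).
\]
\end{thm}

Over a finite extension of $F$, a single Steinberg place of any degree is enough (Corollary \ref{potential}).

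To describe the construction, let $D$ be a central division algebra of dimension $n^2$ over $F$, split at a place $\infty$ of degree one. Let $\fn$ be an effective divisor prime to $\infty$ that contains the ramified places of $D$ and contains some split place $w$ with multiplicity one. Let $X$ be the moduli variety of $\cD$-elliptic sheaves of level $\fn$ \cite{LRS}. It is smooth and projective of dimension $n-1$ over $F$, and $\GL_n(k_w)$ acts on it, where $k_w$ is the residue field. Let $\epsilon$ be the idempotent attached to a generic character of the upper unitriangular subgroup of $\GL_n(k_w)$. For a finite set of places $S$, let $\T^S$ be the spherical Hecke algebra of $\GL_n$ outside $S$, and let $K(mS)$ be the principal congruence subgroup of level $m\sum_{v\in S}v$. We deduce Theorem \ref{main} from the next statement.

\begin{thm}\label{relations}
There are a finite set of places $S$ and an integer $m$ with the following property. If $t\in\T^S$ annihilates every function on $\GL_n(F)\backslash\GL_n(\A_F)/K(mS)$, then
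\[
t\circ\epsilon=0\quad\text{in }\CH^{n-1}(X\times X)\otimes\overline{\Q}.
\]
\end{thm}

The idea is to write $t$ as a linear combination of Frobenius traces of Hecke \emph{functors}, each of which is zero on a suitable category of motivic sheaves on the stack of vector bundles. These functors come from additive characters on spaces of sections of a bundle. They vanish for an elementary reason: the affine line has no cohomology with coefficients in an Artin--Schreier sheaf. That reason is valid for motives, so no conservativity conjecture is needed. The motivic sheaf-cycle correspondence of Feng and Khan \cite{FK} then turns each vanishing functor into a rational equivalence.

Some comments on earlier work and on scope are in order. For $n=2$ the variety $X$ is a curve, and Theorem \ref{main} follows from the theory of its Jacobian, as in Drinfeld's work \cite{Drinfeld}. For $n\geq3$, the papers \cite{LRS} and \cite{Lafforgue} realize $\rho_\pi$ in $\ell$-adic cohomology, and we know of no earlier construction of the Chow motives in this generality. Our method is special to function fields, and it does not show that $M(\pi)$ is finite-dimensional in the sense of Kimura. The local hypotheses on $\pi$ serve to place $\rho_\pi$ in the cohomology of a projective modular variety. We therefore answer only part of the following question.

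\begin{question}
Does every cuspidal representation of $\GL_n(\A_F)$ with central character of finite order have a Chow motive over $F$?
\end{question}

The paper is organized as follows. Section \ref{functors} concerns motivic sheaves on stacks of vector bundles. Its central point is Proposition \ref{reconstruction}, which obtains every sheaf in a certain category from one Poincar\'e sheaf by a Hecke functor. The vanishing functors are produced in Theorem \ref{vanishing}. In Section \ref{construction} we pass from functors to cycles, prove Theorem \ref{relations}, and then construct $M(\pi)$ and compute its $L$-function. Section \ref{literature} explains where the ingredients come from and records Corollary \ref{potential}.

\textbf{Notation:} Let $F$ be the function field of a smooth projective geometrically connected curve $C$ over a finite field $k$. Coefficients are in $\Lambda=\overline{\Q}$. Put $G=\GL_n$. Let $N$ be its upper unitriangular subgroup, $B^-$ its lower triangular subgroup, and $P$ the stabilizer of the first basis vector $e_1$. The letter $\kappa$ denotes an arbitrary algebraically closed extension of $k$, and $F_\kappa$, $\A_\kappa$ are the function field and adeles of $C_\kappa$. When we work over $\kappa$, places are points of $C(\kappa)$, and a set of places of $F$ stands for its preimage. We write $\cO_v\subset F_v$ for completions and $\varpi_v$ for a uniformizer.

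\section{Hecke functors and Whittaker coefficients}\label{functors}

In this section we lift relations between Hecke operators to the vanishing of Hecke functors. Fix a nonzero rational differential $\omega$ on $C$ and a finite nonempty set of places $S$ containing its zeros and poles. Put $C^\circ=C\setminus S$ and $\T=\T^S$.

\subsection{Motivic sheaves}
For an Artin stack $Y$ locally of finite type over $k$ or $\kappa$, let $\DM(Y)$ be the category of motivic sheaves with coefficients in $\Lambda$, with its six operations; see \cite{CD} and \cite[\S3]{FK}. An object is zero if all its geometric stalks are zero. Write $\langle a\rangle=(a)[2a]$. The words \emph{up to a twist} always refer to some $\langle a\rangle$. In $\DM(\kappa)$ we have
\begin{equation}\label{tate}
\Hom(\one,\one)=\Lambda,\qquad \Hom(\one,\one\langle a\rangle)=0\ \ (a\neq0),\qquad \Hom(\one,\one\langle a\rangle[1])=0\ \ (a\in\Z).
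\end{equation}
A constructible object $\cA$ has $\ell$-adic realizations. If it is defined over $k$, it has a Frobenius trace function $\tr\cA\colon Y(k)\to\Lambda$.

Fix a nontrivial character $\psi$ of $k$. For a function $f$ on $Y$, let $\cL(f)$ be the Artin--Schreier motive with trace function $\psi\circ f$. Then $\cL(f+f')=\cL(f)\otimes\cL(f')$. If $f$ is a nonconstant affine function on an affine space, the $!$-pushforward of $\cL(f)$ to a point is zero, because translations act trivially on the motive of the affine line. These two facts give Fourier inversion by the usual proof. Thus for a map of vector bundles $E^0\to E^1$, the Fourier transform is an equivalence
\[
\DM\bigl(\ker(E^{1*}\to E^{0*})\bigr)\longrightarrow\DM(E^1/E^0),
\]
and its inverse is, up to a twist, the transform for $\psi^{-1}$.

If a connected unipotent group with a homomorphism $\chi$ to $\mathbb{G}_a$ acts on $Y$, we call $\cA$ \emph{$\chi$-equivariant} when its pullback by the action is $\cL(\chi)\boxtimes\cA$. This condition is stable under cones and direct summands.

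\subsection{Hecke functors}\label{hecke}
A \emph{level} is a group $K=\prod K_v$ with $K_v=G(\cO_v)$ for $v\notin S$, such that for $v\in S$ the group $K_v$ is conjugate to the preimage in $G(\cO_v)$ of a smooth algebraic subgroup of some $G(\cO_v/\varpi_v^b)$. Let $\Bun_K$ be the stack of vector bundles of rank $n$ with $K$-structure. Its groupoid of $\kappa$-points is $G(F_\kappa)\backslash G(\A_\kappa)/K$, where $g$ gives the bundle with lattices $g_v\cO_v^n$ at $v\notin S$.

Let $\Coh^d$ be the stack of torsion sheaves of length $d$ on $C^\circ$. Let $\Hk^d$ classify inclusions $\cE\subset\cE'$ of objects of $\Bun_K$ with $\cE'/\cE\in\Coh^d$. Denote by $p_1,p_2,\beta$ the maps to $\cE$, $\cE'$ and $\cE'/\cE$. For $r\in\DM(\Coh^d)$, we define a functor on $\DM(\Bun_K)$ and its transpose by
\[
r*\cA=p_{1!}(\beta^*r\otimes p_2^*\cA),\qquad r*'\cA=p_{2!}(\beta^*r\otimes p_1^*\cA).
\]
The same formulas make sense for functions on $k$-points. They identify the space $\T^+_d$ of functions on $\Coh^d(k)$ with a subspace of $\T$. The sum $\T^+=\bigoplus_d\T_d^+$ is the polynomial algebra on the usual operators $T_{v,i}$, for $v\notin S$ and $1\leq i\leq n$, and $\T$ is obtained from it by inverting the $T_{v,n}$.

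Let $\widetilde{\Coh}{}^d$ classify torsion sheaves with a complete flag of subsheaves. It is smooth of dimension $0$, proper over $\Coh^d$, and smooth over $(C^\circ)^d$. Let $\Spr_d$ be the pushforward of $\one$ to $\Coh^d\times(C^\circ)^d$. Using $\Spr_d$ in place of $r$ gives functors
\[
\sH^d,\ \sH'^d\colon\DM(\Bun_K)\longrightarrow\DM\bigl((C^\circ)^d\times\Bun_K\bigr).
\]
They are the $d$-fold iterates of $\sH^1$ and $\sH'^1$. Write $\sH_x$ and $\sH'_x$ for their fibres at a point $x\in(C^\circ)^d(\kappa)$. Finally, let $\sE_{v,i}$ and $\sE'_{v,i}$ be the functors defined by the inclusions $\cE\subset\cE'\subset\cE(v)$ with $\cE'/\cE$ of length $i$.

\begin{lem}\label{springer}
\begin{enumerate}
\item The evident $\fS_d$-equivariant structure on $\Spr_d$ over the locus of distinct points extends uniquely to all of $\Spr_d$.
\item Up to a twist, $\sE_{v,i}$ is a direct summand of the $i$-th iterate of $\sH_v$.
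\end{enumerate}
\end{lem}

Here and below, actions of finite groups are taken in the homotopy category. This suffices for forming invariants.

\begin{proof}
For $\sigma\in\fS_d$, the group $\Hom(\Spr_d,\sigma^*\Spr_d)$ is $\CH_0(Z_\sigma)_\Lambda$, where $Z_\sigma$ classifies two flags on one torsion sheaf whose sequences of supports differ by $\sigma$. The map $\widetilde{\Coh}{}^d\to\Coh^d$ is small \cite{Laumon}. Hence $Z_\sigma$ has dimension $0$, and its only component of that dimension is the closure of the locus of distinct points. So a morphism over that locus extends uniquely, which proves (1).

The torsion sheaves of length $i$ supported at $v$ form the nilpotent cone modulo $\GL_i$, and their flags form its Springer resolution $T^*\mathrm{Fl}$. The Gysin map of the zero section gives a map from a twist of the constant sheaf at the origin to the pushforward of $\one$. Restriction to the zero section followed by integration over $\mathrm{Fl}$ gives a map back. The composite is the self-intersection number $\pm i!$, which proves (2).
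\end{proof}

By uniqueness, the structure on $\Spr_{d+1}$ is compatible with that on $\Spr_d$. The cyclic permutation therefore gives an $\fS_d$-equivariant isomorphism
\begin{equation}\label{commute}
\sH_v\circ\sH^d\cong\sH^d\circ\sH_v .
\end{equation}
Over the tuples that avoid $v$, it is the isomorphism that exchanges two disjoint modifications.

\begin{defn}
A \emph{Hecke kernel} of degree $d$ is an object of $\DM(\Coh^d)$ of the form
\[
r_\cG=\bigl(\pr_{1!}(\Spr_d\otimes\pr_2^*\cG)\bigr)^{\fS_d},
\]
where $\cG$ is a constructible $\fS_d$-equivariant object on $(C^\circ)^d$ defined over $k$.
\end{defn}

Thus $r_\cG*\cA=(\pr_!(\cG\otimes\sH^d\cA))^{\fS_d}$, and by \eqref{commute} this functor commutes with every $\sH_v$.

\subsection{Whittaker coefficients}\label{whittaker}
For $u\in N(\A_\kappa)$ put $\chi(u)=\sum_v\Res_v(\omega\sum_iu_{i,i+1})$. This homomorphism vanishes on $N(F_\kappa)$. For $m\geq1$ and $v\in S$, put $b_v=m+\ord_v\omega$ and $a_v=\diag(1,\varpi_v^{b_v},\dots,\varpi_v^{(n-1)b_v})$, and define
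\[
J_v^+(m)=a_v\bigl(1+\varpi_v^mM_n(\cO_v)\bigr)a_v^{-1},\qquad J_v(m)=a_vN(\cO_v)a_v^{-1}\cdot J_v^+(m).
\]
We omit $m$ when it is understood, and write $J^+\subset J$ for the resulting levels. Then $\chi$ induces a character of the unipotent group $J/J^+$. We have $J_v^+=(J_v^+\cap N)(J_v^+\cap B^-)$, and the second factor shrinks to the identity as $m$ grows.

Put $I=mS$ and $L_i=\cO(-(i-1)(I+\dv\omega))$. The stack $\Bun_{J^+}$ classifies bundles $\cE$ with an isomorphism $\cE|_I\cong(L_1\oplus\dots\oplus L_n)|_I$. The \emph{mirabolic stack} $\Bun'$ classifies such bundles together with a map $s\colon L_1\to\cE$ that is the standard inclusion along $I$. The nonempty fibres of the projection
\[
\phi\colon\Bun'\longrightarrow\Bun_{J^+}
\]
are affine spaces. The functors of Section \ref{hecke} are also defined on $\Bun'$, using inclusions that respect $s$, and $\phi_!$ commutes with $r*'$. Let $\cW^d$ be the category of $(J,\chi)$-equivariant objects on the part of $\Bun'$ where $\deg\cE=d+\sum\deg L_i$.

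In the rest of this subsection, $\cA$ is an object on $\Bun_{K,\kappa}$ or on $\Bun'_\kappa$. We write $\cA(g)$ for its stalk at $g$, or for its pullback if $g$ varies in an algebraic family. On $\Bun'$ we take $s=e_1$. In that case $\cA(g)$ is defined when $g_v\in P(F_v)J_v$ for all $v\in S$, and we set it equal to zero if $e_1\notin g_v\cO_v^n$ for some $v\notin S$. In both cases $\cA(g)$ is left invariant under $P(F_\kappa)$.

Let $V\subset N$ be generated by root subgroups, and let $V'\subset V(\A_\kappa)$ be a congruence subgroup. The quotient $[V]=V(F_\kappa)\backslash V(\A_\kappa)/V'$ is a stack of finite type, built as a tower of vector bundle stacks. Write $\int_{[V]}$ for the $!$-pushforward to a point, twisted by $\langle\dim[V]\rangle$. It does not change when $V'$ shrinks. It is invariant under translations and satisfies Fubini's theorem. Define
\[
W_\cA(g)=\int_{[N]}\cA(ug)\otimes\cL(-\chi(u))\ \in\DM(\kappa).
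\]
We have $W_\cA(ug)\cong\cL(\chi(u))\otimes W_\cA(g)$ as $u$ varies in an algebraic family. Integrating over $u$ shows that $W_\cA(g)=0$ if $\chi$ is a nonzero linear form on a vector subgroup of $N(\A_\kappa)\cap gKg^{-1}$. We call this argument \emph{comparing characters}. For instance, suppose that $v\notin S$ and $g_v=\diag(\varpi_v^{-\lambda_1},\dots,\varpi_v^{-\lambda_n})$. Then $W_\cA(g)=0$ unless $\lambda_1\leq\dots\leq\lambda_n$.

By a \emph{partition} we mean a finitely supported family $\lambda=(\lambda_v)_{v\notin S}$ with $0\leq\lambda_{v,1}\leq\dots\leq\lambda_{v,n}$. It gives a diagonal element $\varpi^{-\lambda}\in G(\A_\kappa)$. We order partitions by dominance at each place. Let $\sE_\lambda$ be the composite of the functors $\sE_{v,i}$, where $i$ runs over the column lengths of $\lambda_v$ for all $v$, and define $\sE'_\lambda$ likewise.

\begin{lem}\label{pieri}
Let $g_v=1$ for all $v\notin S$, and let $\lambda$ be a partition.
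\begin{enumerate}
\item The object $W_{\sE_{v,i}\cA}(g\varpi^{-\lambda})$ is an iterated extension of twists of the objects $W_\cA(g\varpi^{-\lambda}\varpi_v^{-\eta})$, one for each $\eta\in\{0,1\}^n$ with sum $i$. The same holds for $\sE'_{v,i}$, with $\varpi_v^{\eta}$ in place of $\varpi_v^{-\eta}$.
\item If $W_{\sH_y\cA}(g)=0$ for all $y\in(C^\circ)^{|\lambda|}(\kappa)$, then $W_\cA(g\varpi^{-\lambda})=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The first object in (1) is the integral of $W_\cA$ over a Grassmannian. The Schubert cells are affine spaces consisting of lattices $\varpi_v^{-\lambda_v}u\varpi_v^{-\eta}\cO_v^n$ with $u\in N(\kappa)$. The element $\varpi_v^{-\lambda_v}u\varpi_v^{\lambda_v}$ lies in $N(\cO_v)$, on which $\chi$ vanishes. So the integrand is constant on each cell. This proves (1) for $\sE_{v,i}$, and the proof for $\sE'_{v,i}$ is the same.

Part (1) is the Pieri rule for elementary symmetric functions. It shows that $W_{\sE_\lambda\cA}(g)$ is an extension of twists of the $W_\cA(g\varpi^{-\mu})$ with $\mu\leq\lambda$, in which $\mu=\lambda$ occurs once. Now (2) follows from Lemma \ref{springer}(2) by induction on $\lambda$.
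\end{proof}

The next lemma is a form of the Fourier expansion of Piatetski-Shapiro and Shalika. Equivariance at one place does the work that cuspidality usually does.

\begin{lem}\label{fourier}
Let $S'\subset S$ be nonempty. Suppose that for each $v\in S'$ the level is $J_v^+$, the object $\cA$ is $(J_v,\chi)$-equivariant, and $g_v\in P(F_v)J_v$. If $\cA(g)\neq0$, then after enlarging $\kappa$ there is $\gamma\in P(F_\kappa)$ such that $W_\cA(\gamma g)\neq0$ and $\gamma g_v\in N(F_v)J_v$ for all $v\in S'$.
\end{lem}

\begin{proof}
Let $V_i\subset N$ consist of the matrices whose off-diagonal entries lie in the first $i$ rows. Put $P_i=V_i\cdot\diag(1_i,\GL_{n-i})$, so that $P_1=P$ and $P_n=N$. Define $W_i$ like $W_\cA$, with $V_i$ in place of $N$. Then $W_0=\cA$ and $W_{n-1}=W_\cA$. Suppose that $W_{i-1}(g)\neq0$ and $g_v\in P_i(F_v)J_v$ for $v\in S'$. It suffices to find $\gamma\in P(F_\kappa)$ with $W_i(\gamma g)\neq0$ and $\gamma g_v\in P_{i+1}(F_v)J_v$.

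The object $u\mapsto W_{i-1}(ug)$ on $[V_i/V_{i-1}]$ is nonzero. After enlarging $\kappa$, its Fourier transform has a nonzero stalk at some column vector $\xi\in F_\kappa^{n-i}$. Explicitly,
\[
\int_{[V_i]}\cA(ug)\otimes\cL\Bigl(-\sum_v\Res_v\omega\bigl(u_{1,2}+\dots+u_{i-1,i}+z(u)\xi\bigr)\Bigr)\neq0,
\]
where $z(u)=(u_{i,i+1},\dots,u_{i,n})$. For $v\in S'$, write $g_v\in V_i(F_v)\diag(1_i,h)J_v$. Comparing characters on the $i$-th row of $J_v\cap N$ gives
\[
\Res_v(\omega\,zh^{-1}\xi)=\Res_v(\omega\,ze_1)\qquad\text{for all }z\in\bigoplus_{j=1}^{n-i}\varpi_v^{-jb_v}\cO_v .
\]
Hence the $j$-th entry of $h^{-1}\xi-e_1$ lies in $\varpi_v^{m+(j-1)b_v}\cO_v$. This means that $h^{-1}\xi=h'e_1$ for some $h'$ with $\diag(1_i,h')\in J_v^+$. In particular $\xi\neq0$.

Choose $\gamma'\in\GL_{n-i}(F_\kappa)$ with $\gamma'\xi=e_1$, and put $\gamma=\diag(1_i,\gamma')$. The integral above is $W_i(\gamma g)$. Since $\gamma'hh'$ fixes $e_1$, we also have $\gamma g_v\in P_{i+1}(F_v)J_v$.
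\end{proof}

\subsection{The Poincar\'e sheaf}\label{poincare}
Take $[N]$ with level $N(\A_\kappa)\cap J^+$. It is defined over $k$ and classifies objects of $\Bun_{J^+}$ with a flag that has graded pieces $L_1,\dots,L_n$ and is standard along $I$. The \emph{Poincar\'e sheaf} $\cP\in\cW^0$ is the $!$-pushforward of $\cL(\chi)$ along $[N]\to\Bun'$. Define
\[
\Psi\colon\DM((C^\circ)^d)\longrightarrow\cW^d,\qquad\Psi(\cG)=\pr_!(\cG\otimes\sH'^d\cP).
\]

\begin{lem}\label{adjoint}
The functor $\Psi$ has a left adjoint $\Psi^L$, given up to a twist by $\Psi^L(\cB)=W_{\sH^d\cB}(1)$. It preserves constructibility. The adjunction commutes with extension of the ground field and with tensoring by motives over that field. Moreover, $W_\cP(1)$ is a twist of $\one$.
\end{lem}

\begin{proof}
We use Laumon's tower of Fourier transforms. For $0\leq i\leq n$, let $\cZ_i$ classify coherent sheaves $\cM$ of rank $n-i$ and degree $d+\sum_{j>i}\deg L_j$, locally free along $S$, with an isomorphism $\cM|_I\cong\bigoplus_{j>i}L_j|_I$. For $i<n$, let $\cZ'_i$ classify in addition a map $L_{i+1}\to\cM$ that is standard along $I$. Such a map is injective. We have $\cZ_n=\Coh^d$, and the relevant part of $\Bun'$ is open in $\cZ'_0$.

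Taking the cokernel makes $\cZ'_{i-1}\to\cZ_i$ the vector bundle stack of extensions of $\cM$ by $L_i(-I)$. By Serre duality, $\Ext^1(\cM,L_i(-I))$ is dual to $\Hom(L_{i+1},\cM)$, and $\cZ'_i$ is closed in the total space of the latter. Closed pushforward followed by Fourier transform is thus a fully faithful functor $\DM(\cZ'_i)\to\DM(\cZ'_{i-1})$. Consider the composite
\[
\DM((C^\circ)^d)\to\DM(\widetilde{\Coh}{}^d)\to\DM(\cZ_n)\to\DM(\cZ'_{n-1})\to\dots\to\DM(\cZ'_0)\to\DM(\Bun').
\]
By base change, it is defined by the correspondence that classifies chains of bundles $\cE_0\subset\dots\subset\cE_d$ with $\cE_0\in[N]$ and with successive quotients in $\Coh^1$. The Fourier pairings add up to $\chi(\cE_0)$. So the composite is $\Psi$.

Each arrow is made of smooth pullbacks, proper pushforwards and Fourier transforms. Each of these has a left adjoint, given up to a twist by the transposed correspondence with $\psi$ inverted. This proves the formula for $\Psi^L$ and the compatibilities. The formula preserves constructibility, since it integrates only over projective bundles and vector bundle stacks.

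Finally let $d=0$. Then $\cZ'_{n-1}$ is a point, and the image of $\one$ in $\DM(\cZ'_0)$ is the extension of $\cP$ by zero. Full faithfulness gives $\Psi^L\cP=\one$.
\end{proof}

\begin{cor}\label{free}
The $\ell$-adic realizations of the objects $\sE'_\lambda\cP$ are linearly independent in the Grothendieck group. The map $t\mapsto t*'\tr\cP$ is injective on $\T^+$.
\end{cor}

\begin{proof}
By Lemmas \ref{pieri} and \ref{adjoint}, the object $W_{\sE'_\lambda\cP}(\varpi^{-\mu})$ is zero unless $\mu\leq\lambda$, and is a twist of $\one$ for $\mu=\lambda$. Taking Euler characteristics gives the first claim. The same triangularity holds for functions on $k$-points and monomials in the $T_{v,i}$, which gives the second.
\end{proof}

By Lemma \ref{springer}, the functor $\Psi$ is invariant under permutations of $(C^\circ)^d$. Hence $\Psi^L\cB$ is $\fS_d$-equivariant, the group $\fS_d$ acts on $\Psi\Psi^L\cB$, and the unit of the adjunction is invariant.

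\begin{prop}\label{reconstruction}
For every constructible $\cB\in\cW^d$, the unit $\cB\to(\Psi\Psi^L\cB)^{\fS_d}$ is an isomorphism. Consequently $\cB\cong r*'\cP$ for the Hecke kernel $r=r_{\Psi^L\cB}$.
\end{prop}

\begin{proof}
First, $\Psi^L$ detects the zero object of $\cW^d$. Indeed, if $\cB\neq0$, Lemma \ref{fourier} with $S'=S$ and the Iwasawa decomposition give a partition $\lambda$ of size $d$ with $W_\cB(\varpi^{-\lambda})\neq0$. Then $\Psi^L\cB\neq0$ by Lemma \ref{pieri}(2).

So we may check the claim after applying $\Psi^L$. Put $\cG=\Psi^L\cB$. By the triangle identity, the composite
\[
\cG\longrightarrow(\Psi^L\Psi\cG)^{\fS_d}\xrightarrow{\ c\ }\cG
\]
is the identity, where $c$ is the counit. It therefore suffices to show that $c$ is split injective on the stalk at each $y\in(C^\circ)^d(\kappa)$.

The functor $\Psi^L\Psi$ is given by a kernel on $(C^\circ)^d\times(C^\circ)^d$. Writing $\delta_x$ for the skyscraper at $x$, the stalk of this kernel at $(y,x)$ is
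\[
\cK_{y,x}=(\Psi^L\Psi\delta_x)_y,
\]
which is a twist of $W_{\sH_y\sH'_x\cP}(1)$. By Lemma \ref{pieri} and \eqref{tate}, it is a direct sum of twists of $\one$. There is one summand for each way to build a partition by adding boxes at the points of $x$ and then to empty it by removing boxes at the points of $y$. So $\cK_{y,x}=0$ unless $y\in\fS_dx$. In that case the number of summands is
\[
f(x)=\sum_\lambda f_\lambda^2 .
\]
Here $\lambda$ runs over the partitions with $|\lambda_v|$ equal to the multiplicity of $v$ in $x$, and $f_\lambda$ is the product of the numbers of standard tableaux of the shapes $\lambda_v$.

Each $\sigma\in\fS_d$ with $\sigma x=y$ gives an element of
\[
\Hom(\Psi\delta_x,\Psi\delta_y)=\Hom(\cK_{y,x},\one).
\]
We claim that these elements span a space of dimension at least $f(x)$. We may take $y=x$ and pass to an $\ell$-adic realization. The stabilizer of $x$ then acts on $\sH'_x$ by Springer's action. By \cite{Lusztig}, we have $\sH'_x=\bigoplus_\lambda R_\lambda\otimes\sH'_\lambda$ up to a shift. The $R_\lambda$ are pairwise nonisomorphic irreducible representations of dimensions $f_\lambda$, and $\sH'_\lambda$ is convolution with the intersection complex of the Schubert variety of $\lambda$. The class of that complex is a nonzero polynomial in the classes defining the $\sE'_{v,i}$. Hence $\sH'_\lambda\cP\neq0$ by Corollary \ref{free}. So every $R_\lambda$ occurs in $\Psi\delta_x$, which proves the claim.

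By \eqref{tate}, it follows that $\cK_{y,x}\cong\one^{f(x)}$ and that the map $\cK_{y,x}\to\bigoplus_{\sigma x=y}\one$ is split injective. Therefore
\[
(c\circ\sigma)_{\sigma\in\fS_d}\colon\ (\Psi^L\Psi\cG)_y=\bigoplus_{x\in\fS_dy}\cK_{y,x}\otimes\cG_x\longrightarrow\bigoplus_{\sigma\in\fS_d}\cG_y
\]
is split injective. On the invariants all of its components are equal to $c$. So $c$ is split injective there.
\end{proof}

\subsection{Hecke functors that vanish}
Let $\fa_m\subset\T$ be the annihilator of the space of all functions on $\Bun_{J^+(m)}(k)$. Since $J^+(m)$ is conjugate to $K(mS)$, this is the ideal that appears in Theorem \ref{relations}.

\begin{prop}\label{kernels}
Every $t\in\fa_m\cap\T_d^+$ is a linear combination of trace functions of Hecke kernels $r$ such that $W_{r*\cA}(1)=0$ for all $\kappa$ and all $\cA\in\DM(\Bun_{J^+(m),\kappa})$.
\end{prop}

\begin{proof}
The function $b=t*'\tr\cP$ on $\Bun'(k)$ is equivariant and has finite support. The transpose of $t$ kills $\phi_!\tr\cP$, so $b$ has sum zero on each fibre $A$ of $\phi$. As $A$ is an affine space, $b|_{A(k)}$ is a linear combination of functions $\psi\circ l$ with $l$ affine and nonconstant.

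For such a pair $(A,l)$, let $\cB\in\cW^d$ be the $!$-pushforward of $\cL(\chi)\boxtimes\cL(l)$ along the action map $J/J^+\times A\to\Bun'$. Then $b$ is a linear combination of the functions $\tr\cB$. The composite of the action map with $\phi$ factors through the projection to $J/J^+$, so $\phi_!\cB=0$.

By Proposition \ref{reconstruction}, each $\cB$ is $r*'\cP$ for a Hecke kernel $r$. By Corollary \ref{free}, the operator $t$ is the corresponding combination of the functions $\tr r$. These kernels satisfy $r*'\phi_!\cP=0$.

Now carry out this construction with $\psi^{-1}$ in place of $\psi$. By the projection formula, $W_{r*\cA}(1)$ is then a twist of the $!$-pushforward to a point of $\cA\otimes(r*'\phi_!\cP)$, which is zero.
\end{proof}

\begin{thm}\label{vanishing}
Let $w\in S$ with $S\neq\{w\}$. Let $K$ be a level over $\overline{k}$ with $K_v=J_v^+(1)$ for $v$ above $w$, and let $U\subset\Bun_K$ be a quasi-compact open substack. There is an integer $m$ with the following property. For every $d$, each $t\in\fa_m\cap\T_d^+$ is a linear combination of trace functions of Hecke kernels $r$ such that
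\[
(r*\cA)|_U=0
\]
for all $\kappa$ and all $\cA\in\DM(\Bun_{K,\kappa})$ that are $(J_v(1),\chi)$-equivariant at the places above $w$.
\end{thm}

\begin{proof}
We first bound the Whittaker coefficients that control stalks on $U$. By Riemann--Roch and quasi-compactness, there is an integer $b$ such that every geometric point of $U$ has a representative $g$ with
\[
g_v\in P(F_v)J_v(1)\ \ (v\mid w),\qquad g_v^{-1}e_1\in\cO_v^n\ \ (v\notin S),\qquad g_v^{-1}e_1\in\varpi_v^{-b}\cO_v^n\ \ (v\in S).
\]
Indeed, we need only a section with prescribed values above $w$ and bounded poles on the rest of $S$. Enlarge $b$ so that $K_v\supset1+\varpi_v^bM_n(\cO_v)$ for $v\in S$.

Suppose that an equivariant object $\cA_1$ has $\cA_1(g)\neq0$. By Lemma \ref{fourier}, we have $W_{\cA_1}(\gamma g)\neq0$ for some $\gamma\in P(F_\kappa)$. Write $\gamma g_v\in N(F_v)\varpi_v^{-\lambda_v}h_v$ with $\lambda_v\in\Z^n$ and $h_v\in G(\cO_v)$. Since $\gamma$ fixes $e_1$, we have $\lambda_{v,1}\geq0$ for $v\notin S$ and $\lambda_{v,1}\geq-b$ for $v\in S$. Comparing characters shows that $\lambda=(\lambda_v)_{v\notin S}$ is a partition, and that $\lambda_{v,i+1}\geq\lambda_{v,i}-b-\ord_v\omega$ for $v\in S$. The sum of all the $\lambda_{v,i}$ is a degree, and so is bounded on $U$. Therefore the $\lambda_v$ with $v\in S$ lie in a fixed finite set.

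Let $g'$ have components $\varpi_v^{-\lambda_v}h_v$ at $v\in S$ and $1$ elsewhere. We can now fix $m$, depending only on $K$ and $U$, such that in every case
\begin{equation}\label{bounded}
W_{\cA_1}(g'\varpi^{-\lambda})\neq0\qquad\text{and}\qquad J_v^+(m)\cap B^-\subset g'_vK_vg_v'^{-1}\quad(v\in S).
\end{equation}

Next we move from $g'$ to $1$. For $\cA_2$ on $\Bun_{K,\kappa}$, define an object on $\Bun_{J^+(m),\kappa}$ by
\[
\cA_2^\flat(h)=\int_{\prod_{v\in S}J_v^+(m)}\cA_2(hjg')\,dj .
\]
This means pullback to a deep enough level, followed by normalized $!$-pushforward along a torsor under a unipotent group. The operation takes place at $S$, so it commutes with $r*$. In the decomposition $J_v^+=(J_v^+\cap N)(J_v^+\cap B^-)$, the character $\chi$ vanishes on the first factor, and the second factor acts trivially by \eqref{bounded}. Hence $W_{\cA_2^\flat}(1)\cong W_{\cA_2}(g')$.

Let $r$ be one of the kernels given by Proposition \ref{kernels} for this $m$. Suppose that $\cA_1=r*\cA$ has a nonzero stalk on $U$, and take $g'$ and $\lambda$ as in \eqref{bounded}. For every tuple $y$, the isomorphism \eqref{commute} gives
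\[
W_{\sH_y\cA_1}(g')\cong W_{r*\sH_y\cA}(g')\cong W_{r*(\sH_y\cA)^\flat}(1)=0 .
\]
By Lemma \ref{pieri}(2) we get $W_{\cA_1}(g'\varpi^{-\lambda})=0$, which contradicts \eqref{bounded}.
\end{proof}

\section{Constructing a motive attached to $\pi$}\label{construction}

We now convert Theorem \ref{vanishing} into a statement about cycles. In \S\ref{traces} we list the facts about traces that we use, and in \S\ref{ell} we present the moduli of $\cD$-elliptic sheaves as a fixed point locus. Theorem \ref{relations} is proved in \S\ref{cycles} and Theorem \ref{main} in \S\ref{motives}.

\subsection{Background on traces}\label{traces}
Let $(c_0,c_1)\colon Z\to A\times A$ be a correspondence of Artin stacks over $\kappa$, and let $\cK\in\DM(A)$ be constructible. A \emph{cohomological correspondence} of degree $j$ is a map $c_{1!}c_0^*\cK\to\cK\langle-j\rangle$. It has a trace in $\CH_j(\Fix Z)_\Lambda$ \cite[\S6]{FK}. The trace commutes with external products, and with restriction to open substacks of $A$ or $Z$. We need four further properties.

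\begin{enumerate}
\item[(T1)] For a morphism of correspondences that is proper on both $A$ and $Z$, the trace commutes with pushforward \cite[\S6.2]{FK}.
\item[(T2)] For a morphism of correspondences that is smooth on both $A$ and $Z$, the trace of the pullback is the Gysin pullback of the trace along the map of derived fixed loci \cite[Proposition 6.2.2]{FK}.
\item[(T3)] Let $Y$ and $\cK$ be defined over $k$. For the Frobenius correspondence $(\Fr,\mathrm{id})$ of $Y$, the trace of the canonical map $\Fr^*\cK\to\cK$ is the fundamental class of $Y(k)$ weighted by $\tr\cK$. This is an equality of numbers, so it follows from its $\ell$-adic version \cite[Theorem 0.4]{GV}.
\item[(T4)] Let $Y$ be a variety over $k$ with a closed subvariety $Y_0$. Consider the product of the Frobenius correspondence of $Y$ with a correspondence $Z$ on $A$. If $\cK$ restricts to zero on $Y_0\times A$, then every trace vanishes on $Y_0(k)\times\Fix Z$. Indeed, the product is contracting near $Y_0\times A$, so the trace there is that of the restriction. This is Varshavsky's theorem \cite{Varshavsky}, proved for motives in \cite[Theorem 5.2.13]{Jin} and \cite[\S7]{FK}.
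\end{enumerate}

Whenever we use (T2), the stack $A$ is smooth, $c_1$ is smooth, and $c_0$ factors through Frobenius. The derived fixed loci are then classical and smooth, and the Gysin map is the ordinary pullback.

\subsection{The moduli of $\cD$-elliptic sheaves}\label{ell}
Let $D$, $\infty$, $\fn$ and $w$ be as in the introduction, and let $\cD$ be a maximal order of $D$ over $C$. Take $S$ to contain $\infty$, the support of $\fn$, and the zeros and poles of $\omega$.

Let $\cX$ be the smooth stack over $k$ that classifies chains $\cE=(\dots\subset\cE_i\subset\cE_{i+1}\subset\cdots)$ of locally free right $\cD$-modules of rank one, trivialized along $\fn$, with $\cE_{i+n}=\cE_i(\infty)$ and with successive quotients of length $n$. Work over $\kappa=\overline{F}$, and let $o\in C^\circ(\kappa)$ be the generic point. Let $\cH$ classify pairs of chains with compatible inclusions $\cF_i\subset\cE_{i+1}$ whose cokernels have length $n$ and are supported at $o$. The maps $h,h'\colon\cH\to\cX$ to $\cF$ and $\cE$ are smooth and proper of relative dimension $n-1$. By the definition of a $\cD$-elliptic sheaf, the fixed locus of the correspondence
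\[
(\Fr\circ h',\,h)\colon\cH\longrightarrow\cX\times\cX
\]
is the moduli space $\Ell$ of $\cD$-elliptic sheaves of level $\fn$ over $\kappa$.

The group $\Z$ shifts the indices and permutes the possible degrees simply transitively. The quotient $\Ell/\Z$ is $X_\kappa$, where $X$ is smooth and projective of dimension $n-1$ over $F$ \cite[\S\S4--6]{LRS}. An element $t\in\T_d^+$ acts by the finite \'etale correspondence of inclusions $\cE\subset\cE'$ of $\cD$-elliptic sheaves, weighted by $t(\cE'/\cE)$. This action extends to $\T$ and commutes with the finite group $(\cD|_\fn)^\times$.

By Tsen's theorem, $D$ splits over $F_{\overline{k}}$. Morita equivalence therefore identifies $\cX_{\overline{k}}$ with $\Bun_K$ for a level $K$, compatibly with modifications outside $S$. The functor $h_!h'^*$ becomes $\sH_o$ composed with the shift of indices. Let $\sN=\Res_{k_w/k}N$, which acts on the trivialization at $w$. After conjugating, we may assume that $K_v=J_v^+(1)$ for $v\mid w$, that $\sN_{\overline{k}}=\prod_{v\mid w}J_v(1)/J_v^+(1)$, and that the generic character defining $\epsilon$ comes from $\chi$.

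The stack $\Coh^d_\cD$ of torsion $\cD$-modules of length $nd$ on $C^\circ$ is a $k$-form of $\Coh^d$. The definition of $r_\cG$ applies to it verbatim. The resulting object has the same trace function, because $\cD$ splits over the henselization of each closed point of $C^\circ$. So each Hecke kernel $r$ acts on $\DM(\cX)$, and this action is defined over $k$.

\subsection{From vanishing functors to rational equivalences}\label{cycles}
To prove Theorem \ref{relations} we may increase the multiplicities of $\fn$ at the ramified places, since this replaces $X$ by a finite \'etale Hecke-equivariant cover. The chains underlying the points of $\Ell$ of a given degree form a bounded family, independently of these multiplicities. Choose a shift-stable open substack $U\subset\cX$ over $k$ that contains them, is defined by a condition on the chain alone, and is quasi-compact in each degree.

Take $\fn$ so large that $\Hom(\cE_0,\cE'_0(w-\fn))=0$ for all $\cE,\cE'\in U$ of equal degree. Then the existence of a map of chains $\cE\to\cE'$ that respects the trivializations along $\fn-w$ is a closed condition. Such a map is unique and is an isomorphism. Hence
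\[
a\colon\sN\times\cX\longrightarrow\cX\times\cX,\qquad(u,\cE)\longmapsto(\cE u,\cE)
\]
is a closed immersion over $U\times U$. Put $\cK=a_!(\cL(\chi)\boxtimes\one)$. It is $\chi$-equivariant in the first variable.

\begin{lem}\label{diagonal}
There is a cohomological correspondence of degree $n-1$ on $\cK$, supported on $\cH\times\cH$, whose trace in $\CH_{n-1}(\Ell\times\Ell)_\Lambda$ is
\[
z=\sum_{u\in N(k_w)}\psi(\chi(u))\,\Gamma_u ,
\]
where $\Gamma_u$ is the graph of $u$.
\end{lem}

\begin{proof}
We have $\Fr^*\cK\cong\cK$, and $(h'\times h')^*\cK$ is the pushforward of $\cL(\chi)$ from $\sN\times(\cH\times_{h',\cX,h'}\cH)$. Restrict to the closed diagonal $\sN\times\cH$, and then integrate along $h$. This defines the cohomological correspondence.

All fixed points lie over $U\times U$, so we may compute the trace there. Over this open set we have a pushforward along closed immersions from the correspondence $\sN\times\cH$. The cohomological correspondence being pushed forward is the smooth pullback of the Frobenius structure of $\cL(\chi)$ on $\sN$. The formula follows from (T3), (T2) and (T1).
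\end{proof}

\begin{prop}\label{tracehecke}
Let $r$ be a Hecke kernel, acting on the first variable. There is a cohomological correspondence on $r*\cK$, supported on $\cH\times\cH$, whose trace is $(\tr r)\circ z$.
\end{prop}

\begin{proof}
Let $r=r_\cG$ have degree $d$, and let $\mathrm{sym}\colon(C^\circ)^d\to C^{(d)}$ be the map to the symmetric power of the complete curve. Define
\[
\sR(\cK)=\bigl(\mathrm{sym}_!(\cG\otimes\sH^d\cK)\bigr)^{\fS_d}\in\DM(C^{(d)}\times\cX\times\cX).
\]
Its pushforward along $C^{(d)}$ is $r*\cK$. The functor $\sR$ commutes with $\Fr^*$ because it is defined over $k$. It commutes with $(h\times h)_!(h'\times h')^*$ by \eqref{commute}. Applying $\sR$ to Lemma \ref{diagonal} therefore gives a cohomological correspondence $\mathfrak{c}$ on $\sR(\cK)$. It is supported on the product of the Frobenius correspondence of $C^{(d)}$ with $\cH\times\cH$. We push $\mathfrak{c}$ forward along $C^{(d)}$. By (T1), the resulting trace is the sum over $Q\in C^{(d)}(k)$ of the traces of $\mathfrak{c}$ on $\{Q\}\times\Ell\times\Ell$.

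The object $\sR(\cK)$ vanishes over the divisors that meet $S$. By (T4), these divisors contribute nothing.

To compute the other terms, restrict to divisors in $C^\circ$. No $k$-rational divisor contains $o$, so we may also shrink the correspondence to the open part where the divisor avoids $o$. There \eqref{commute} is the exchange of disjoint modifications, and $\mathfrak{c}$ has a geometric description. Let $\Hk^d$ now be the Hecke stack of $\cX$. Let $\cH^\sharp$ classify inclusions $(\cF,\cE)\subset(\cF',\cE')$ of points of $\cH$ such that $\cF'/\cF\cong\cE'/\cE$ lies in $\Coh^d_\cD$ and is supported away from $o$. It is a correspondence on $\Hk^d$, through $\Fr(\cE\subset\cE')$ and $(\cF\subset\cF')$. Consider the maps
\[
\Coh^d_\cD\times\cX\xleftarrow{\ (\beta,\,p_2)\ }\Hk^d\xrightarrow{\ (\dv,\,p_1)\ }(C^\circ)^{(d)}\times\cX .
\]
Both lift to $\cH^\sharp$ and give morphisms of correspondences. The left morphism is smooth and the right one is proper. Take their products with the correspondence $\cH$ on the second variable. By base change, the restriction of $\mathfrak{c}$ is obtained as follows. Form the external product of the Frobenius structure of $r$ with the cohomological correspondence of Lemma \ref{diagonal}, pull it back on the left, and push it forward on the right.

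By (T3), the external product has trace $(\tr r)\times z$. The fixed locus of $\cH^\sharp$ classifies inclusions $\cE\subset\cE'$ of $\cD$-elliptic sheaves, and it is \'etale over $\Coh^d_\cD(k)\times\Ell$. So (T2) and (T1) show that the sum of the remaining terms is $(\tr r)\circ z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relations}]
Let $U^0$ be the part of $U$ of one fixed degree, and take $m$ from Theorem \ref{vanishing} for $U^0$. Hecke operators shift the degree of bundles, so $\fa_m$ is a graded ideal. The $T_{v,n}$ are invertible, so it suffices to treat $t\in\fa_m\cap\T^+_d$.

By Theorem \ref{vanishing}, such a $t$ is a linear combination of functions $\tr r$ for which $r*\cK$ vanishes on $U^0\times\cX$. To see the vanishing, apply that theorem at each geometric point of the second factor. By Proposition \ref{tracehecke}, each cycle $(\tr r)\circ z$ is then zero on the part of $\Ell\times\Ell$ over $U^0\times\cX$. That part of the cycle lies on a single copy of $X_\kappa\times X_\kappa$, where it is a nonzero multiple of $(\tr r)\circ\epsilon$. Thus $t\circ\epsilon=0$ over $\overline{F}$. Chow groups with coefficients in $\Lambda$ inject under field extension, so the same holds over $F$.
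\end{proof}

The ideal $\fa_m$ is stable under transposition, and all generic characters of $N(k_w)$ are conjugate. So the theorem does not depend on the direction in which correspondences are read.

\subsection{The Chow motives and their $L$-functions}\label{motives}
Fix a place $v\notin S$. Some $f\in F^\times$ that is congruent to $1$ modulo $\fn$ has divisor $b(v-\deg(v)\infty)$ with $b\geq1$. The central operator $Z=T_{v,n}^b$ then acts trivially on $X$. By Theorem \ref{relations}, the algebra $\T$ acts on the Chow motive $(X,\epsilon)$ through
\[
\overline{\T}=\T/(\fa_m,Z-1).
\]
The following isolation statement is of a standard kind; compare \cite{CaiXu}.

\begin{lem}\label{isolate}
Let $\theta\colon\T\to\Lambda$ be the Hecke character of a cuspidal representation of $G(\A_F)$. There is $e\in\T$ with $\theta(e)=1$ such that $te=\theta(t)e$ in $\overline{\T}$ for all $t\in\T$. In particular, $e$ is idempotent in $\overline{\T}$.
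\end{lem}

\begin{proof}
Let $V$ be the space of all functions on $G(F)\backslash G(\A_F)/K(mS)$. We first check that $\overline{\T}$ acts faithfully on $V^{Z=1}$. Modulo $Z-1$, any operator is a sum of homogeneous terms of degrees in $[0,\deg Z)$. Suppose that it kills $V^{Z=1}$. Testing on functions supported in one degree class modulo $\deg Z$ shows that each term lies in $\fa_m$.

Let $V_j\subset V$ consist of the functions whose constant terms vanish for all parabolics with more than $j$ blocks. Then $V_n=V$, and $V_1$ is the space of cuspidal functions. For $j>1$, constant terms embed $V_j/V_{j-1}$ in a finite sum of spaces of cuspidal functions of fixed level on proper Levi subgroups $L$. On such a space, $\T$ acts through the spherical Hecke algebra $\T_L$, which is integral over $\T$.

Cuspidal functions on $L$ of fixed level are supported on a set that is finite modulo a central lattice \cite{Harder}. So their space is dual to a finitely generated $\T_L$-module. Hence every character of the image of $\T_L$ belongs to a cusp form on $L$. By lying over and the theorem of Jacquet and Shalika \cite{JS}, the character $\theta$ does not factor through the action of $\T$ on this space. Multiplying suitable annihilators, we find $e_1\in\T$ with $\theta(e_1)=1$ and $e_1V\subset V_1$.

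The module $V_1^{Z=1}$ is finite-dimensional and semisimple. Choose $e_2\in\T$ with $\theta(e_2)=1$ that projects it onto its $\theta$-eigenspace, and put $e=e_2e_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\infty$ be the given place of degree one. Every character of finite order of $F_\infty^\times$ extends to an idele class character of finite order, which has an Artin motive. After twisting, we may therefore assume that $\pi_\infty$ is the Steinberg representation.

Let $D$ have invariants $1/n$ and $-1/n$ at the two other square-integrable places, and be split elsewhere. By \cite{BR}, the representation $\pi$ corresponds to an automorphic representation $\Pi$ of $(D\otimes\A_F)^\times$. It occurs with multiplicity one and is determined by almost all of its components. Choose a place $w\neq\infty$ where $D$ is split and $\pi$ is unramified. Choose $\fn$, containing $w$ once, so large that $\Pi^\infty$ has vectors of level $\fn$, including the newvectors at the split places.

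We next cut the space of these vectors down to a line. The representation $\pi_w$ is generic and unramified, so it is a full principal series. Its vectors of level $w$ form the permutation representation on flags in $k_w^n$, on which $\epsilon$ has rank one. At the other split places, the newvector is cut out by averaging over a subgroup of $(\cD|_\fn)^\times$ \cite{JPSS}. At a ramified place $v$, the restriction of $\Pi_v$ to $\cD_v^\times$ is multiplicity free, because $D_v^\times/F_v^\times\cD_v^\times$ is cyclic. So there is an idempotent $\epsilon'\in\Lambda[(\cD|_{\fn-w})^\times]$ such that $\epsilon\epsilon'$ has rank one on the vectors of level $\fn$ in $\Pi^\infty$.

Let $e$ be given by Lemma \ref{isolate} for the character by which $\T$ acts on these vectors. The correspondences $e$, $\epsilon$ and $\epsilon'$ commute. By Theorem \ref{relations}, their product is idempotent modulo rational equivalence. Define
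\[
M(\pi)=(X,\,e\epsilon\epsilon').
\]
Only finitely many elements of $\Lambda$ are involved, so this Chow motive has coefficients in a number field.

By \cite[Theorems 14.9 and 14.12]{LRS}, the cohomology of the tower of varieties $X$ is accounted for by automorphic representations of $D^\times$. The part belonging to $\Pi$ lies in degree $n-1$ and is, up to semisimplification, $\Pi^\infty\otimes V_\Pi$. Here $V_\Pi$ has dimension $n$. At almost all places $v$, the eigenvalues of geometric Frobenius on $V_\Pi$ are the Satake parameters of $\pi_v$ multiplied by $(\#k_v)^{(n-1)/2}$. (With the opposite convention for the Hecke action, one runs the construction for the contragredient of $\pi$.)

By strong multiplicity one, no other automorphic representation contributes to $M(\pi)$. So its realization has dimension $n$ and semisimplification $\rho_\pi(\frac{1-n}{2})$. The representation $\rho_\pi$ is irreducible and has the same local $L$-factors as $\pi$ at every place \cite{Lafforgue}. This proves the theorem.
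\end{proof}

By construction, $\T$ acts on $(X,e\epsilon)$ by the scalars $\theta(t)$ already in the category of Chow motives. Hence, for any extension $F'/F$, the generalized $\theta$-eigenspace in $\epsilon\CH^*(X_{F'})_\Lambda$ is a true eigenspace and a direct summand. The same holds for all higher Chow groups.

\subsection{Relationship to earlier work}\label{literature}
We close by placing the construction in context and recording a consequence for Galois representations.

\subsubsection{Motives of Hecke characters and modular forms}
The projectors of Flapan and Lang \cite{FL} come from a finite group and from endomorphisms of a Jacobian, so they are idempotent modulo rational equivalence from the start. Scholl \cite{Scholl} also uses a finite group to obtain a Chow motive for a whole space of cusp forms, and he separates the eigenforms modulo homological equivalence. Our $\epsilon$ and $\epsilon'$ play the role of those finite groups. The new point is that the Hecke projector $e$ is itself idempotent on the Chow motive.

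\subsubsection{The geometric Langlands program}
Several ingredients of Section \ref{functors} are motivic forms of known ideas. The tower in Lemma \ref{adjoint} is Laumon's \cite{Laumon}, with a level structure added. The groups $J_v(m)$ are variants of those used by Howe and Rodier \cite{Rodier}. Proposition \ref{reconstruction} is a relative of the geometric Casselman--Shalika formula \cite{FGV1} and of Lysenko's local Rankin--Selberg theorem \cite{Lysenko}. Proving that a Hecke functor vanishes by testing Whittaker coefficients is modelled on the treatment of the vanishing conjecture by Frenkel, Gaitsgory and Vilonen \cite{FGV2}. Traces of motivic sheaves were used to obtain rational equivalences on moduli of shtukas by Feng and Khan \cite{FK}, for special cycles. What we add is the family of kernels in Proposition \ref{kernels}, which accounts for all Hecke relations, and its application to the diagonal.

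\subsubsection{Local systems with maximally unipotent monodromy}
If one allows a finite extension of the base, a single local condition suffices.

\begin{cor}\label{potential}
Let $\rho$ be an irreducible $\overline{\Q}_\ell$-local system of rank $n\geq2$ on a dense open subset of $C$, with determinant of finite order. Suppose that at some place the inertia group has a regular unipotent element in its image. Then over a finite separable extension $F'$ of $F$, the representation $\rho(\frac{1-n}{2})$ is the $\ell$-adic realization of a Chow motive.
\end{cor}

\begin{proof}
Extend the constant field so that the place has degree one, and then pass to a separable cubic extension $F'$ in which it splits completely. The restriction of $\rho$ to $F'$ is semisimple. It is also indecomposable, because of the regular unipotent element, and so it is irreducible. By \cite{Lafforgue}, it corresponds to a cuspidal representation that is a twist of the Steinberg representation at three places of degree one. Theorem \ref{main} applies to this representation.
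\end{proof}

\begin{thebibliography}{FGV02}

\bibitem[BR17]{BR} A.~I. Badulescu and Ph.~Roche, \emph{Global Jacquet--Langlands correspondence for division algebras in characteristic $p$}, Int. Math. Res. Not. (2017); arXiv:1302.5289.

\bibitem[CX22]{CaiXu} L.~Cai and B.~Xu, \emph{Isolation of the cuspidal spectrum: the function field case}, Sci. China Math. \textbf{65} (2022).

\bibitem[CD19]{CD} D.-C. Cisinski and F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[Dri74]{Drinfeld} V.~G. Drinfeld, \emph{Elliptic modules}, Mat. Sb. \textbf{94} (1974), 594--627.

\bibitem[FK24]{FK} T.~Feng and A.~A. Khan, \emph{Modularity of higher theta series II: Chow group of the generic fiber}, arXiv:2403.19711.

\bibitem[FL18]{FL} L.~Flapan and J.~Lang, \emph{Chow motives associated to certain algebraic Hecke characters}, Trans. Amer. Math. Soc. Ser. B \textbf{5} (2018).

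\bibitem[FGV01]{FGV1} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. \textbf{153} (2001), 699--748.

\bibitem[FGV02]{FGV2} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. \textbf{15} (2002), 367--417.

\bibitem[GV20]{GV} D.~Gaitsgory and Y.~Varshavsky, \emph{Local terms for the categorical trace}, arXiv:2012.14257.

\bibitem[Har74]{Harder} G.~Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. \textbf{100} (1974), 249--306.

\bibitem[JPSS81]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981), 199--214.

\bibitem[JS81]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981), 777--815.

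\bibitem[Jin20]{Jin} F.~Jin, \emph{Trace maps in motivic homotopy and local terms}, arXiv:2010.09292.

\bibitem[Kim05]{Kimura} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005), 173--201.

\bibitem[Laf02]{Lafforgue} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem[Lau87]{Laumon} G.~Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. \textbf{54} (1987), 309--359.

\bibitem[LRS93]{LRS} G.~Laumon, M.~Rapoport and U.~Stuhler, \emph{$\cD$-elliptic sheaves and the Langlands correspondence}, Invent. Math. \textbf{113} (1993), 217--338.

\bibitem[Lus81]{Lusztig} G.~Lusztig, \emph{Green polynomials and singularities of unipotent classes}, Adv. Math. \textbf{42} (1981), 169--178.

\bibitem[Lys02]{Lysenko} S.~Lysenko, \emph{Local geometrized Rankin--Selberg method for $\GL(n)$}, Duke Math. J. \textbf{111} (2002), 451--493.

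\bibitem[Rod75]{Rodier} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. \textbf{466}, Springer, 1975, 151--171.

\bibitem[Sch90]{Scholl} A.~J. Scholl, \emph{Motives for modular forms}, Invent. Math. \textbf{100} (1990), 419--430.

\bibitem[Var07]{Varshavsky} Y.~Varshavsky, \emph{Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom. Funct. Anal. \textbf{17} (2007), 271--319.

\end{thebibliography}

\end{document}
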